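\documentclass[11pt]{book}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \textbf{q.e.d.}\medskip}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ep}{\varepsilon}
\begin{document}

\title{The Compact Four-dimensional $\kappa$-solutions of the Ricci Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\chapter{Introduction}

In \cite{P}, Perelman proved that singularities of the three-dimensional Ricci flow are modeled on \emph{$\kappa$-solutions}. These are the complete nonflat ancient solutions that have bounded non-negative curvature operator and are $\kapp$-noncollapsed at all scales. In any dimension, such a solution blows down as $t\to-\infty$ to a shrinking soliton, its \emph{asymptotic shrinker}. The three-dimensional $\kappa$-solutions were classified by Brendle \cite{Br} and Brendle--Daskalopoulos--\v{S}e\v{s}um \cite{BDS}. In dimension four, Haslhofer has conjectured a complete list \cite[Conjecture 1.3]{Has}. Its compact members are symmetric spaces, Perelman's rotationally symmetric oval, and solutions obtained from the ellipsoids
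\[
E^{L,a}\doteqdot\{L^{-2}(a^2x_1^2+(1-a)^2x_2^2)+x_3^2+x_4^2+x_5^2=1\}\subset\R^5,\qquad 0<a<1.
\]
We call a compact ancient solution \emph{ellipsoidal} if it is a limit of rescaled Ricci flows starting from ellipsoids $E^{L_j,a_j}$ with $L_j\to\infty$.

The unresolved compact case is that of a \emph{bubble-sheet oval}, a $\kappa$-solution on $S^4$ whose asymptotic shrinker is $\R^2\times S^2$. Solutions asymptotic to $\R\times S^3$ are classified in \cite{BDNS,Heb}, and the steady solitons on the list are treated in recent preprints of Deng \cite{De} and Fang \cite{Fa}. Asymptotics of ovals with $SO(k)\times SO(n-k+1)$ symmetry are obtained in \cite{DDSZ}, and Bamler and Lai \cite{BL2} study general asymptotically cylindrical flows. For the mean curvature flow the corresponding classification is known \cite{CDDHS,CH,BL1}. There two solutions can be subtracted, because they lie in one Euclidean space. Two Ricci flows must first be identified with each other, including near their tips, where they are not known in advance to be close.

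Our argument has a point of contact with the space-time approach of Chow and Knopf \cite{CK}, which extends that of Chow and Chu \cite{CC}. They regard a Ricci flow as a degenerate metric on space-time, and observe that it has many compatible connections that evolve by the Ricci flow. These are obtained by coupling the flow to closed forms that solve heat equations. The forms then become part of the curvature and obey its maximum principle. Following them, we consider the Hessians of solutions of the heat equation, in our case \emph{ancient} ones. A matrix inequality for the Lichnerowicz heat equation, which these Hessians solve, shows that parallel space-time vector fields appear at the tips of an oval. The ancient solutions themselves serve as coordinates on space-time. Since they are defined on each flow separately, they allow us to compare two flows that may be far apart. We obtain the following.\medskip

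\noindent\textbf{Main Theorem: }\emph{Every bubble-sheet oval is ellipsoidal.}\medskip

No symmetry or rate of convergence is assumed. The Main Theorem follows from a rigidity statement, Theorem \ref{rigid}: up to scaling, a bubble-sheet oval is determined by the two smallest eigenvalues of $\Rc/R$ at one suitable point of space-time. Together with known results, it proves the compact case of Haslhofer's conjecture.\medskip

\noindent\textbf{Corollary A: }\emph{A compact simply connected four-dimensional $\kappa$-solution is a round $S^4$, a Fubini--Study $\mathbb{CP}^2$, a product of two round $2$-spheres, Perelman's oval, or ellipsoidal.}\medskip

We do not treat the noncompact case of the conjecture. Nor do we prove that the width ratio used in \cite{Has} to label the ellipsoidal solutions distinguishes them.

Several devices come from elsewhere. Weighting the difference of two flows by a power of $R$, and blowing up to a vanishing theorem, is due to Bamler and Kleiner \cite{BK}. Our use of non-integer weights follows Simon \cite{Si}, and our construction of ancient solutions adapts the three-circles argument of Ding \cite{Di}. The matrix equation in \S\ref{asym} is the analog of one found by Du and Haslhofer \cite{DH} for the mean curvature flow. We prove the asymptotics in that section because we need them, and claim no novelty for them.

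\medskip The argument is divided into three parts:
\begin{itemize}
\item In \S\ref{ST}, we collect facts about $\kappa$-solutions and prove a localized matrix inequality that requires no upper bound on $|t|R$.
\item In \S\ref{Cal}, we construct caloric coordinates. We use them to show that two flows differ, to leading order, by a quadratic polynomial times the Ricci tensor.
\item In \S\ref{Ov}, we analyze the tips of an oval and then prove Theorem \ref{rigid}, the Main Theorem, and Corollary A.
\end{itemize}

\chapter{The space-time of a $\kappa$-solution\label{ST}}

\section{The space-time connection}

Write $\Box\doteqdot\partial_t-\Delta$, and call $u$ \emph{caloric} if $\Box u=0$. The inverse metric $g^{ij}$, extended by zero, is a degenerate metric on the cotangent bundle of space-time. The connections of \cite{CK} that we use have the nonzero Christoffel symbols
\[
\tilde\Gamma_{ij}^k=\Gamma_{ij}^k,\qquad\tilde\Gamma_{i0}^k=-R_i^k,\qquad\tilde\Gamma_{00}^k=-\tfrac12\nabla^kR+\nabla^ku ,
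\]
with $u$ caloric. Their curvature is Hamilton's Harnack quadratic plus the term $\nabla\nabla u$. On spatial tensors, the operator $\tilde\Box\doteqdot\tilde\nabla_0-\Delta$ does not depend on $u$. For a symmetric $2$-tensor $h$, put $(\Rm*h)_{ij}\doteqdot R_{ipqj}h^{pq}$ and $\LL h\doteqdot\tilde\Box h-2\Rm*h$. This is the Lichnerowicz heat operator, and
\begin{gather}
\LL\Rc=0,\qquad\LL(\nabla\nabla u)=0,\qquad\LL(\psi g)=(\Box\psi)g-2\psi\Rc,\label{L}\\
\Box\langle\nabla\psi,\nabla u\rangle=\langle\nabla\Box\psi,\nabla u\rangle-2\langle\nabla\nabla\psi,\nabla\nabla u\rangle\label{Boch}
\end{gather}
for any function $\psi$ and caloric $u$. When $\Rm\ge0$, the operator $\LL$ satisfies the null eigenvector condition of the space-time maximum principle \cite{CK}. The solution $\nabla\nabla u-c\Rc$ is the spatial covariant derivative of the space-time vector field $c\,\partial_t+\nabla u$.

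\section{Compactness and reduced distance}

For a space-time point $q=(y_q,t_q)$, let $\tau=t_q-t$. Let $\ell=\ell_q$, $V_q(\tau)$, and $\nu=\nu_q$ be the reduced distance, reduced volume, and conjugate heat kernel measures based at $q$. The \emph{core} of $q$ at a given time is the nonempty set $\{\ell\le3\}$.

The \emph{blow-up} at $q$ is the flow rescaled so that $R(q)=1$ and $t_q=0$. The \emph{blow-down} at $(q,r)$ is $r^{-2}g(t_q+r^2t)$, based in the core at $t=-1$. We pass to subsequences without comment.

Let $\C$ denote $\R^2\times S^2$ with the metric $dx^2+2|t|g_{S^2}$ for $t<0$. It has $R=1/|t|$, potential $\ell=1+|x|^2/4|t|$, and Gaussian density $2/e$. A \emph{model} is $\C$ or the product of a line with a three-dimensional Bryant soliton. An \emph{oval} is a bubble-sheet oval.

An ancient four-dimensional flow is \emph{admissible} if it is complete, nonflat, and $\kappa$-noncollapsed, has $\Rm\ge0$, satisfies Hamilton's trace Harnack inequality, and has $V_q\ge2/e$ for all $q$. Here $\kappa$ is a small universal constant. Ovals and models are admissible by \cite[\S7.3]{P}. We do not require bounded curvature. The following facts are standard; see \cite[\S\S7, 11]{P}, and see \cite{Ye,CZ} and \cite[Theorem 20.9]{RF3} for flows without an upper curvature bound.

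\begin{enumerate}
\item[(K1)] Blow-ups of admissible flows subconverge smoothly, for $t\le0$, to an admissible flow, and $\ell$ and $V$ converge. In particular $|\nabla^i\Rm|\le C_iR^{1+i/2}$. A lower volume bound on a unit ball bounds the curvature at its center.

\item[(K2)] One has $|\nabla\ell|^2+R\le3\ell/\tau$, $|\partial_\tau\ell|\le C\ell/\tau$, $4\tau\ell\ge d_{t_q}(y_q,\cdot)^2$, and $\Box(\tau\ell)\ge-2$ in the barrier sense. For $y$ in the core, $1+\ell$ is uniformly comparable to $1+d_t(y,\cdot)^2/\tau$.

\item[(K3)] Suppose $V_{q_j}(r_j^2\tau)$ tends to a constant less than $1$ that is independent of $\tau$, as it does if $q_j$ is fixed and $r_j\to\infty$. Then the blow-downs at $(q_j,r_j)$ subconverge for $t<0$ to a nonflat shrinker with that density, and $\ell$ converges to its potential. The shrinker is a finite quotient of $S^4$, $\mathbb{CP}^2$, $S^2\times S^2$, $\R\times S^3$, or $\C$ \cite{H86,MW}. Only $S^4$, $\R\times S^3$, and $\C$ have density at least $2/e$, and only $\C$ has equality.

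\item[(K4)] If an admissible flow is locally reducible at time $t_0$, then for $t\le t_0$ it is the product of a line and a simply connected three-dimensional $\kappa$-solution. If that factor is noncompact, the flow is a model \cite{Br}.
\end{enumerate}
Fact (K4) follows from the strong maximum principle \cite{H86}, because products of two nonflat surfaces and nontrivial quotients violate $V\ge2/e$. It applies in particular if $\Rc$ has a null vector.

By (K2), $e^{Ct/r^2}(1+\tau\ell/r^2)^k$ is a supersolution of $\Box$ for large $C=C(k)$. So on an oval or a model, any subsolution $u$ of polynomial growth satisfies
\begin{equation}
u\le(1+\ell)^k\text{ at }\tau=r^2\quad\Longrightarrow\quad u\le C_k(1+\tau\ell/r^2)^k\text{ for }\tau\le r^2.\label{sub}
\end{equation}
In particular $\int(1+\ell)^k\,d\nu\le C_k$. Thus $\nu$-integrals of quantities bounded by polynomials in $\ell$ pass to limits.

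An oval has $\Rm>0$ and shrinks to a round point \cite{H86}. If it does so at $t=0$, then $|\partial_tR|\le CR^2$ gives $R\ge c/|t|$.

We also use separation of variables on $\C$, in $L^2$ of the Gaussian probability measure. On $S^2(\sqrt{2|t|})$, the operator $-2|t|\Delta$ has eigenvalues $0,2,6,\dots$ on functions, $1,5,11,\dots$ on vectors, and $2,8,16,\dots$ on trace-free symmetric tensors. This gives:
\begin{enumerate}
\item[(S)] Solutions of $\Box u=0$, $\tilde\Box X=0$, and $\LL h=0$ are orthogonal sums of homogeneous solutions, with norms proportional to $|t|^{i/2}$, $i\in\mathbb Z$.
\begin{itemize}
\item The functions with $i\le1$ span the space $\PP_1(\C)$ of affine functions of $x$.
\item Those with $i\le2$ span a space $\PP_2(\C)$ of dimension $9$. It is obtained by adding $x_kx_l+2t\delta_{kl}$ and $tY$, where $Y$ is a first spherical harmonic.
\item The tensors with $i\le-1$ span $\{P\Rc:P\in\PP_1(\C)\}$.
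\item Those with $i\le0$ span the space of all $P\Rc+\nabla\nabla u$, where $P(x,t)$ is a caloric polynomial of degree at most $2$ in $x$ and $u\in\PP_2(\C)$.
\end{itemize}
\end{enumerate}

\section{A localized matrix inequality}

The potential in $\LL$ is not $O(1/|t|)$ near the tips of an oval. Our aim in this section is an analog of (\ref{sub}) that holds nevertheless. Fix $\ep=1/64$.

\begin{lemma}\label{escape}
Let $q$ be a point at time $0$ of an admissible flow, and let $v$ be a vector at $q$ with $\Rc(v,v)>0$. For every $K$ there are $T>0$ and a smooth bounded domain $\Omega$ with the following property. If $H\ge0$ and $(\LL+2\ep R)H\ge0$ on $\overline\Omega\times[-T,0]$, and if $H\ge R^{-1/4}\Rc$ on the core at time $-T$, then $H(v,v)\ge K$.
\end{lemma}

\begin{proof}
Say that $H$ is \emph{$\mu$-large at $\tau$} if $H\ge\mu(\Rc-g/4\tau)$ on the core at time $-\tau$. We claim that there are $\Theta$ and $\tau_0$ with this property: if $\tau\ge\tau_0$, $\Omega$ is large enough, and $H$ is $\mu$-large at $\Theta\tau$, then $H$ is $\Theta^{-1/8}\mu$-large at $\tau$.

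Let $\chi$ be a cutoff function of $\ell$ that equals $1$ for $\ell\le5/2$ and $0$ for $\ell\ge3$. At time $-\Theta\tau$ we have $H\ge\chi H\ge\mu\chi(\Rc-g/4\Theta\tau)$. So $H/\mu$ dominates the Dirichlet solution of $\LL+2\ep R$ with initial data $\chi(\Rc-g/4\Theta\tau)$, on a domain of radius $C\sqrt{\Theta\tau}$ about the core.

On the shrinker $(\R^{4-m}\times S^m,dx^2+g_S)$ with $\tau=1$, this solution at time $-1$ is
\[
\tfrac14\Theta^{-\ep m}\psi\,(g_S-\Theta^{-1}dx^2).
\]
Here $\psi$ is the scalar Dirichlet heat flow of $\chi$, so $c\le\psi\le1$ near the core, with $c$ independent of $\Theta$. Since $\ep m\le1/16$, for large $\Theta$ this tensor strictly exceeds $\frac14\Theta^{-1/8}(g_S-dx^2)=\Theta^{-1/8}(\Rc-g/4)$. The claim follows from (K3).

Take $T=\Theta^i\tau_0$. As $R\le9/T$ on the core, $H$ is $cT^{1/4}$-large at $T$, and hence $cT^{1/8}$-large at $\tau_0$. If $\tau_0$ is large, it follows that $H(e,e)\ge cT^{1/8}$ on the core at time $-\tau_0$, where $e$ is a top unit eigenvector of $\Rc$.

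Fix a large domain $\Omega_0$ independent of $T$. Let $\sigma\ge0$ be the Dirichlet solution on $\Omega_0$ of the equation adjoint to $\tilde\Box$, with pole $v\otimes v$ at $q$. Since $\tilde\Box H\ge-CH$ there,
\[
H(v,v)\ge c\int_{\Omega_0}\langle\sigma,H\rangle\,dg(-\tau_0).
\]
By the strong maximum principle, a null vector of $\sigma$ is orthogonal to all $\tilde\nabla$-parallel translates of $v$ along paths in $\Omega_0$ on which time does not increase. By (K4) and $\Rc(v,v)>0$, the span of these translates contains the image of $\Rc$ if $\Omega_0$ is large. Hence $\sigma\ge c\,e\otimes e$ on the core. So $H(v,v)\ge cT^{1/8}$, with $c$ independent of $T$.
\end{proof}

Define
\[
G_r\doteqdot\Rc+r^{-1/2}(R+r^{-2})^{3/4}g.
\]
Then $G_r$ decreases in $r$, and $r^{-2}g\le G_r\le2(R+r^{-2})g$. Let $\|h\|_{q,r}$ be the least $\Lambda$ such that $\pm h\le\Lambda(1+\ell)^4G_r$ for $r^2\le\tau\le2r^2$.

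\begin{theorem}\label{LYH}
Let $\LL h=0$ for $0<\tau\le2r^2$ on an oval or a model. In the latter case assume that $|h|=o(\ell^4)$ at spatial infinity, locally uniformly in time. Then, with a universal constant $C$,
\[
\pm h\le C\|h\|_{q,r}\,(1+\tau\ell/r^2)^4\,G_r\qquad\text{for }0<\tau\le r^2.
\]
\end{theorem}

\begin{proof}
Take $r=1$ and $t_q=0$. Let $\phi=4\log(1+\ell)$ at $t=-1$. Extend $\phi$ to be constant in time for $t\le-1$ and caloric for $t\ge-1$. Then $|\nabla\phi|\le4$, and $e^\phi\le C(1+\tau\ell)^4$ for $t\geq -1$ by (\ref{sub}). Put
\[
Q=R+1,\qquad F=(2-Q^{-1/4})\Rc+\ep Q^{3/4}g,\qquad\Phi=e^{\phi+A(t+1)_+}.
\]
We have $\ep G_1\le F\le2G_1$, and $\Phi$ is comparable to $(1+\ell)^4$ on $[-2,-1]$. So it suffices to find a universal $A$ such that the inequality $h<\Phi F$ on $[-2,-1]$ persists for $t<0$.

Suppose not. Then there are examples with $A_j\to\infty$ in which $\Phi F-h$ acquires a first null vector $v_j$, at a point $q_j$ with $t>-1$. There the maximum principle and (K1) give
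\[
0\ge\big((A_j-|\nabla\phi|^2)F-2\nabla_{\nabla\phi}F+\LL F\big)(v_j,v_j)\ge\big((A_j-16)\ep Q^{3/4}-CQ^2\big)|v_j|^2 .
\]
Hence $Q_j\doteqdot Q(q_j)\to\infty$. The flows $g_j=Q_jg$ based at $q_j$ converge to an admissible flow. Moreover $\hat Q\doteqdot Q/Q_j\to R$, and the normalized $v_j$ converge to a unit vector $v$.

On compact subsets of the limit, the oscillation of $\phi$ is $O(Q_j^{-1/2})$. In space this is the gradient bound. In time it follows by integrating the heat equation against a test function. The factor $e^{A_j(t+1)_+}$ is smaller in the past, so $\Phi\le(1+O(Q_j^{-1/2}))\Phi(q_j)$. Therefore
\[
H_j\doteqdot Q_j^{1/4}\big(2\Rc-h/\Phi(q_j)\big)+\ep\hat Q^{3/4}g_j
\]
satisfies
\[
H_j\ge\hat Q^{-1/4}\Rc-o(1)g_j,\qquad H_j(v_j,v_j)=\Rc(v_j,v_j).
\]
Concavity and $\Box R=2|\Rc|^2$ give $\Box\hat Q^{3/4}\ge\frac32\hat Q^{-1/4}|\Rc|^2$. So by (\ref{L}),
\[
(\LL+2\ep\hat Q)H_j\ge\big(\tfrac32\ep\hat Q^{-1/4}|\Rc|^2-o(1)\big)g_j .
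\]

On a set $\Omega\times[-T,0]$ in the limit, let $H\ge0$ be the Dirichlet solution of $(\LL+2\ep R)H=\frac32\ep R^{-1/4}|\Rc|^2g$ with initial data $\chi R^{-1/4}\Rc$. Here $\chi$ is a cutoff function equal to $1$ on the core. Comparing $H_j$ with the corresponding Dirichlet solutions for $g_j$, we obtain $\Rc(v,v)\ge H(v,v)$ for all $\Omega$ and $T$. The source term is positive, so $\Rc(v,v)>0$. This contradicts Lemma \ref{escape}.
\end{proof}

\chapter{Caloric coordinates\label{Cal}}

\section{Ancient caloric functions}

For a caloric function $u$ on an oval or a model, put
\[
[u]_r=[u]_{q,r}\doteqdot\sup_{\tau=r^2}(1+\ell)^{-4}|\nabla u|.
\]
On a model we consider only functions of polynomial growth. For $d=1,2$, let $\PP_d$ be the space of ancient caloric functions with $[u]_r=O(r^\gamma)$ as $r\to\infty$ for some $\gamma<d$. It does not depend on $q$. On $\C$ it is the space defined in (S).

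\begin{lemma}\label{cal}
On every oval and every model, the following hold.
\begin{enumerate}
\item[(a)] There are universal $\delta$ and $C$ such that if $V_q(\delta r^2)\le2/e+\delta$ and $u\in\PP_d$, then
\[
|\nabla u|\le C[u]_{q,r}\big(1+\tau(1+\ell)/r^2\big)^{(2d-1)/4}\qquad\text{for all }\tau>0.
\]
\item[(b)] $\dim\PP_1=3$ and $\dim\PP_2=9$. If blow-ups converge to a model $N$, or blow-downs converge to $N=\C$, then suitable bases of $\PP_d$ converge smoothly to a basis of $\PP_d(N)$.
\item[(c)] On a model, $\PP_2$ embeds each time-slice, and an element of $\PP_2$ that vanishes on an open subset of space-time is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\gamma\in(d-1,d)$. We claim that for each small $\theta$ there is $\delta$ such that, whenever $V_q(\delta r^2)\le2/e+\delta$ and $u$ is caloric for $\tau\le r^2$,
\begin{equation}
[u]_{\theta r}\ge\theta^\gamma[u]_r\quad\Longrightarrow\quad[u]_{\theta^2r}\ge\theta^\gamma[u]_{\theta r}.\label{cone}
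\end{equation}
Take a sequence with $\delta\to0$, $r=1$, and $[u_j]_1=1$. By (K3) and (\ref{sub}), it converges, modulo constants, to a caloric function $u$ on $\C$ for $-1<t<0$. Expand $u$ in spherical harmonics and in a Taylor series at $(x,t)=(0,0)$. This gives $u_0\in\PP_d(\C)$ with $|\nabla(u-u_0)|\le C(|x|^2+|t|)^{d/2}$ where $\tau\ell\le1$ and $\tau\le1/2$. The region $\tau\ell\ge1$ contributes $O(s^8)$ to $[u_j]_s$, by (\ref{sub}). Hence
\[
\lim[u_j]_s=[u_0]_s+O(s^d)\qquad\text{for }s\le1/2.
\]
Since $[u_0]_{\theta^2}\ge c\theta^{d-1}[u_0]_\theta$, the implication (\ref{cone}) follows for small $\theta$.

If $u\in\PP_d$ is nonconstant and $\gamma$ is close to $d$, the hypothesis of (\ref{cone}) holds at arbitrarily large scales $\theta^{-i}r$. It therefore holds at all such scales that satisfy the condition on $V_q$. The normalized blow-downs of $u$ are then nonconstant elements of $\PP_d(\C)$, so $[u]_s\le s^{d-1+o(1)}$ as $s\to\infty$. We may thus repeat the argument with $\gamma=d-1/2$, obtaining $[u]_s\le C(s/r)^{d-1/2}[u]_r$ for $s\ge r$. Applying (\ref{sub}) at the scale $s^2=r^2+\tau(1+\ell)$ proves (a).

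By (a), the supremum defining $[u]_r$ is attained where $\ell$ is bounded. So a normalized sequence of subspaces of $\PP_d$ converges to a subspace of the same dimension. Blowing down gives $\dim\PP_d\le\dim\PP_d(\C)$.

Conversely, cut off a complement of the constants in $\PP_d(\C)$ at a large radius at time $-1$. On the resulting space, the map $u\mapsto u_0$ is injective modulo constants. So the hypothesis of (\ref{cone}) holds strictly on this space if $\theta$ is small. Transplant the space to the time $\tau=\theta^{-2j}$, solve the heat equation, and iterate (\ref{cone}). Normalizing at a fixed large scale and letting $j\to\infty$ gives the reverse inequality. This proves (b).

Statement (c) is clear on $\C$. Write the Bryant soliton as $ds^2+\varrho(s)^2g_{S^2}$ with $\Rc=\nabla\nabla b$, normalized so that $b'\to1$ and $\varrho^2\sim2s$. The regular solution of $(e^b\varrho^2\varphi')'=2e^b\varphi$ with $\varphi'(0)=1$ satisfies $\varphi'>0$ and $s\varphi'/\varphi\to1$. Carried along the soliton flow, the three functions $\varphi Y$ are caloric and lie in $\PP_2$. Together with the coordinate on the line, they are global coordinates. Finally, $\PP_2$ is finite-dimensional and invariant under the time translations of the soliton. In the stationary frame its elements are therefore exponential polynomials in $t$, with coefficients that solve analytic elliptic systems. So they are real-analytic.
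\end{proof}

The next lemma says that $\PP_1$ detects the relative position of two points.

\begin{lemma}\label{locate}
Let $p_j,q_j$ be points of ovals with $0\le t_{p_j}-t_{q_j}\le\rho_j^2$. Assume that $V_{p_j}(r_j^2)\to2/e$ whenever $r_j/\rho_j\to\infty$. Then one of the following holds along a subsequence.
\begin{enumerate}
\item[(a)] At time $t_{q_j}$, the point $q_j$ is within $C\rho_j$ of a point $y_j$ with $\ell_{p_j}(y_j,t_{p_j}-2\rho_j^2)\le C$.
\item[(b)] There are $r_j$ with $r_j/\rho_j\to\infty$, and $x_0\in\R^2\setminus\{0\}$, such that in the blow-downs at $(p_j,r_j)$ the cores of $q_j$ at each time $t<0$ accumulate in $\{|x-x_0|\le C\sqrt{|t|}\}\subset\C$. If $u_j\in\PP_1$ converge to $u\in\PP_1(\C)$, then $u_j(p_j)\to u(0)$ and $u_j(q_j)\to u(x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_j^2\ge2\rho_j^2$ be the least $\tau$ such that the core of $q_j$ meets $\{\ell_{p_j}\le C_0\}$ at time $t_{p_j}-\tau$, where $C_0$ is a large universal constant. It exists because $\ell_{p_j}-\ell_{q_j}\to0$ on the cores as $\tau\to\infty$. If $r_j/\rho_j$ is bounded, (K2) gives (a).

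Otherwise the blow-downs converge to $\C$. By (K2), $1+\ell_{p_j}$ and $1+\ell_{q_j}$ are comparable at each rescaled time $t<0$. So $\nu_{q_j}$ converges to probability measures $\nu_t$, and $u_j(q_j)=\int u_j\,d\nu_{q_j}\to\int u\,d\nu_t$. Thus $x_0\doteqdot\int x\,d\nu_t$ is independent of $t$. It lies within $C\sqrt{|t|}$ of the limit cores, with $C$ universal. The same argument applied to $p_j$ gives $u_j(p_j)\to u(0)$. If $x_0=0$, the limit core at $t=-1/2$ lies in $\{\ell\le1+C^2\}$. This contradicts the minimality of $r_j$ once $C_0>1+C^2$.
\end{proof}

\section{The discrepancy between two flows}

Let $M$ be an oval or $\C$, and let $(M',g')$ be an oval with any extinction time. Let $\iota:u\mapsto u'$ be an isomorphism $\PP_2(M)\to\PP_2(M')$ that fixes the constants and preserves $\PP_1$. For a time-preserving local diffeomorphism $f$ from $M$ to $M'$, define $W$ by $\partial_tf=df(W)$. The \emph{discrepancy} of $f$ is the triple
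\[
\big(f^*g'-g,\ \ W,\ \ u\mapsto u'\circ f-u\big).
\]

For $q=(y,t)$, put $\rho=R(q)^{-1/2}$, $U_q=B_t(y,\rho)\times[t-\rho^2,t]$, and $|u|_q=\rho\sup_{U_q}|\nabla u|$. The \emph{size} of the discrepancy at $q$ is the supremum, over $U_q$ and over $|u|_q\le1$, of
\[
|f^*g'-g|+\rho|W|+|u'\circ f-u|+\rho|\nabla(u'\circ f-u)| .
\]
Let $\E(q)$ be the smaller of $1$ and the infimum of this size over all embeddings $f$ of $U_q$. Thus $\E$ is defined everywhere, whether or not the flows are close.

\begin{lemma}\label{local}
Suppose the blow-ups of $M_j$ at $q_j$ converge to a model $N$, and the size of the discrepancy of $f_j$ at $q_j$ tends to $0$.
\begin{enumerate}
\item[(a)] With the same scaling, $(M_j',f_j(q_j))\to N$, and $f_j$ and $\iota_j$ converge to the identity.
\item[(b)] Suppose $q_j^*\in M_j'$ has the same time as $q_j$, and $|u'(q_j^*)-u(q_j)|=o(|u|_{q_j})$ uniformly in $u$. Then $d(q_j^*,f_j(q_j))=o(\rho_j)$.
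\end{enumerate}
\end{lemma}

\begin{proof}
By (K1), $(M_j',f_j(q_j))$ has an admissible limit, and $f_j$ converges to a time-independent local isometry from $N$ into it. By (K4) and the three-dimensional classification, this limit is $N$. The convergence of $\iota_j$ follows from Lemma \ref{cal}(b,c).

For (b), apply Lemma \ref{locate} to $f_j(q_j)$ and $q_j^*$. In its case (b), Lemma \ref{cal} provides $u_j$ with $|u_j|_{q_j}\le C\rho_j$ such that the values of $u_j'$ at the two points differ by at least $cr_j$. This is excluded. In its case (a), the points stay within $C\rho_j$ of each other by (K2). Their limits then coincide by Lemma \ref{cal}(c).
\end{proof}

\begin{definition}
Let each $M_j$ be $\C$ or an oval extinct at $t=0$, equipped with $z_1,z_2\in\PP_1$ such that $|\nabla z_i|\le1$. Put
\[
\dd^2\doteqdot|t|+z_1^2+z_2^2,\qquad\omega\doteqdot(\dd^2R)^2\,\dd^{1/2}.
\]
The sequence is \emph{tame} if the following hold for all points $q_j\in M_j$ at times $t_j\le-1$.
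\begin{enumerate}
\item[(T1)] The blow-ups at $q_j$ subconverge to a model.
\item[(T2)] If $\dd^2R(q_j)$ is bounded, then the flows $|t_j|^{-1}g(|t_j|t)$ based at $q_j$ subconverge for $t<0$ to $\C$, and $z_i/\sqrt{|t_j|}\to x_i$.
\end{enumerate}
\end{definition}

The constant sequence $\C$ with $z_i=x_i$ is tame. In general $\rho\le C\dd$, and $\dd$ varies by $O(\rho)$ on compact subsets of a blow-up. Hence $\omega\ge c\,\dd^{1/2}$, and $\omega$ varies by a bounded factor on each $U_q$.

\begin{lemma}\label{glue}
For a tame sequence there is $\eta>0$ such that the following holds for large $j$. If $\E\le\Lambda\omega$ for $t\le-1$, then there is an injective map $f$ on $\{\Lambda\omega<\eta,\ t\le-1\}$ whose discrepancy, with each of its derivatives at the scale $\rho$, is $O(\Lambda\omega)$.
\end{lemma}

\begin{proof}
Scale so that $\rho=1$ at $q$, and put $e=\Lambda\omega(q)$. By (T1) and Lemmas \ref{cal} and \ref{local}(a), there are $u_1,\dots,u_4\in\PP_2$ that form uniformly controlled coordinates near $q$, and the $u_a'$ do the same on $M'$. In these coordinates $\Box=\partial_t-g^{ab}\partial_a\partial_b$. By (\ref{Boch}), the components $g^{ab}=\langle\nabla u_a,\nabla u_b\rangle$ of the degenerate metric and the functions $u\in\PP_2$ solve a parabolic system
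\[
\partial_tg^{kl}=g^{ab}\partial_a\partial_bg^{kl}+\mathcal Q^{kl}(g,\partial g),\qquad\partial_tu=g^{ab}\partial_a\partial_bu .
\]
The primed quantities solve the same system, and differ from these by $O(e)$ by the definition of $\E$. Interior estimates show that the map $f_q$ defined by $u_a'\circ f_q=u_a$ has discrepancy $O(e)$ in every $C^k$ on a smaller neighborhood.

Where two such maps overlap, they are close by Lemma \ref{local}(b), if $\eta$ is small. Reading them in the coordinates $u_a'$ then shows that they are $O(e)$-close in every $C^k$. We glue them by taking centers of mass with respect to a partition of unity at the scale $\rho$.

Two points with the same image have nearly the same values of all $u\in\PP_2$. They are therefore close, by Lemma \ref{local}(b) with $M'=M$, or directly if $M=\C$. Since $f$ is locally an embedding, they coincide.
\end{proof}

\section{Comparison of two flows}

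At a point where a flow is close to $\C$, call an orthonormal frame \emph{adapted} if $e_1,e_2$ span the sum of the eigenspaces of the two smallest eigenvalues of $\Rc$. By Lemma \ref{cal}(b), the nine functionals
\begin{equation}
u,\ \nabla_1u,\ \nabla_2u;\qquad\nabla_3u,\ \nabla_4u,\ \ \nabla_k\nabla_lu\ \ (k\le l\le2),\ \ \nabla_3\nabla_3u+\nabla_4\nabla_4u\label{jets}
\end{equation}
are independent on $\PP_2$, and the first three are independent on $\PP_1$. An adapted frame thus determines a basis of $\PP_2$. It consists of the basis of $\PP_1$ dual to the first three functionals, and the basis of their common kernel dual to the last six. Given adapted frames on $M$ and $M'$, we let $\iota$ match these bases.

\begin{proposition}\label{compare}
Let $M_j$ be tame and let $M_j'$ be ovals. Let $o_j$ and $o_j'$ be points with adapted frames at time $-1$. Assume that $\dd(o_j)$ is bounded and that $(M_j',o_j')$ converges to $\C$, based at time $-1$. Then $\Lambda_j\doteqdot\sup_{t\le-1}\E/\omega\to0$. If $\Lambda_j>0$, then along a subsequence the maps $f_j$ of Lemma \ref{glue} satisfy:
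\begin{enumerate}
\item[(a)] $f_j^{-1}$ carries the frame at $o_j'$ to within $O(\Lambda_j)$ of the frame at $o_j$;
\item[(b)] at $t=-1$ one has $\Lambda_j^{-1}(f_j^*g'-g)\to P\Rc+\mathcal L_Xg$ smoothly, where $X$ is a vector field and $P(x)$ is a \emph{nonzero} polynomial of degree at most $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $\Lambda_j>0$, and choose $q_j$ with $e_j\doteqdot\E(q_j)\ge\frac12\Lambda_j\omega(q_j)$. Then
\begin{equation}
\E\le\Lambda_j\omega\le2e_j\,\omega/\omega(q_j).\label{pick}
\end{equation}

We begin with a remark on the case $e_j\to0$. After rescaling at $q_j$, the discrepancies of $f_j$ divided by $e_j$ converge to a triple $(h,W,u\mapsto\dot u)$ on a model. Composing $f_j$ with the flow of $e_jX$ adds to it the \emph{trivial} triple $(\mathcal L_Xg,\partial_tX,Xu)$. The limit is not trivial, since otherwise $\E(q_j)=o(e_j)$.

Put $\beta=\operatorname{div}h-\frac12\nabla\tr h$. Linearizing the Ricci flow gives $\LL h=\mathcal L_{W-\beta}g$. Adding a trivial triple changes $W-\beta$ by $\tilde\Box X$. So after solving
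\begin{equation}
\tilde\Box X=\beta-W,\label{gauge}
\end{equation}
we may assume that $W=\beta$ and $\LL h=0$. If then $h=0$, it follows that $W=0$ and $\Box\dot u=0$.

\medskip\emph{Case 1: $\dd^2R(q_j)\to\infty$ and $e_j\to0$.} In the blow-ups, $\omega/\omega(q_j)\to R^2$. So $|\nabla^ih|\le CR^{2+i/2}$ and $|\nabla^iW|\le CR^{(5+i)/2}$. Using $R\le3\ell/\tau$ and (\ref{sub}), we solve (\ref{gauge}) by Duhamel's formula from $t=-\infty$. The solution satisfies $|X|\le C\tau^{-3/2}(1+\ell)^{5/2}$ and $|\nabla X|\le C\tau^{-2}(1+\ell)^3$.

The new $h$ has $\|h\|_r\le Cr^{-2}$. Letting $r\to\infty$ in Theorem \ref{LYH} gives $h=0$. By Lemma \ref{cal}(a), $|\dot u|\le C\tau^{-3/4}(1+\ell)^C$ for $\tau\ge1$, so $\dot u=0$ by (\ref{sub}). The triple is trivial, which is a contradiction.

\medskip\emph{Case 2: $\dd^2R(q_j)\to\infty$ and $e_j\ge c>0$.} Let $N$ be the limit model. By (\ref{pick}), the $f_j$ are defined on sets exhausting $U=\{R<\eta'\}\subset N$ for some $\eta'>0$, with discrepancy $O(R^2)$. Choose $(y,t_0)$ deep inside $U$, with $t_0=0$ unless $N$ is a cylinder. Based at $f_j(y,t_0)$, the flows $M_j'$ converge for $t\le t_0$ to an admissible flow $N'$. The maps $f_j$ converge to an embedding $f$ of $U\cap\{t\le t_0\}$.

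Along each worldline of $N$ that does not lie on the line of tips, $R$ is comparable to $1/|t|$ as $t\to-\infty$. Since $|W|\le CR^{5/2}$, the flow $\phi_t$ of $-W$ can be normalized to tend to the identity as $t\to-\infty$. Then $F\doteqdot f_t\circ\phi_t$ is independent of $t$.

We first show that $N'$ is a model. Let $y^\pm$ be the translates of $y$ by $\pm L$ along a line factor of $N$. At time $-L^{3/2}$, the ball of radius $4L$ about $y$ lies in $U$, and $f$ is an almost isometric embedding on it. So at that time, as $L\to\infty$,
\[
d(Fy,Fy^\pm)=(1+o(1))L,\qquad d(Fy^+,Fy^-)=(2+o(1))L .
\]
Distances do not increase with time. Near $Fy^\pm$ the curvature is $O((1+t_0-t)^{-1})$ at the scale $(1+t_0-t)^{1/2}$. By \cite[Lemma 8.3(b)]{P}, the last distance therefore decreases by $O(L^{3/4})$ before time $t_0$. So by Toponogov's theorem $N'$ contains a line. It has superlinear volume growth, because it contains $f(U)$. Hence it is a model by (K4).

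We next show that $F$ is an isometry of flows. Away from its tips, a model is $\R^2\times S^2$ with a metric
\[
g_B(t)+\Psi_{|a|}(a\cdot x+b-t)\,g_{S^2}.
\]
Here $g_B(t)\to dx^2$ as $t\to-\infty$, the function $\Psi_{|a|}$ has derivative tending to $2$ at infinity, and the pair $(a,b)\in\R^2\times\R$ determines the flow. The cylinder has $a=0$.

In these fixed coordinates, $\phi_t=\mathrm{id}+O(|t|^{-3/2})$ locally in $C^1$. Hence $F^*g'(t)-g(t)=O(|t|^{-1/2})$. Dividing by $|t|$ gives $F^*g_{S^2}=g_{S^2}$, so $F$ covers an isometry of $S^2$. The horizontal and mixed components then show that $F$ is the product of that isometry and a Euclidean motion, which we take to be the identity. The vertical component gives
\[
\Psi_{|a'|}(a'\cdot x+b'-t)-\Psi_{|a|}(a\cdot x+b-t)\to0 .
\]
Comparing two values of $x$ yields $a'=a$, and then $b'=b$.

By Lemma \ref{cal}, $\iota_j$ converges, and $u'\circ F-u\in\PP_2(N)$ is $O(|t|^{-3/4})$ on the cores. A nonconstant element of $\PP_2$ has a nonconstant blow-down, so $u'\circ F=u$. If $N$ is a cylinder, the convergence of $M_j'$ extends from $t_0$ to $0$ by pseudolocality \cite[Theorem 10.3]{P} and uniqueness \cite{ChZ}. In either case $\E(q_j)\to0$, which is a contradiction.

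\medskip\emph{Case 3: $\dd^2R(q_j)$ is bounded and $\dd(q_j)\to\infty$.} Rescale as in (T2). In the limit, (\ref{pick}) becomes a bound by a multiple of
\begin{equation}
|t|^{1/4}(1+|x|^2/|t|)^{9/4},\label{wt}
\end{equation}
valid for all $t<0$.

Suppose $e_j\to0$. Then $\beta-W$ has Gaussian norm $O(|t|^{-1/4})$. By (S) there is no resonance, so (\ref{gauge}) can be solved mode by mode, with $X$ of norm $O(|t|^{3/4})$. The new $h$ has norm $O(|t|^{1/4})$ both as $t\to0$ and as $t\to-\infty$, so it vanishes by (S). If $u$ is homogeneous of degree $d$, then $\dot u$ has norm $O(|t|^{d/2+1/4})$ and vanishes for the same reason. This is a contradiction.

Suppose $e_j\ge c$. The limit $f$ is defined where (\ref{wt}) is small, and its discrepancy tends to $0$ as $t\to0$ with $|x|^2/|t|$ bounded. Consider the reduced volume of $M_j'$ based at the image of a point with $x=0$ at time $t_j$, where $t_j\to0$ slowly. By monotonicity it tends to $2/e$ at every fixed scale. So $M_j'\to\C$ by (K3), and $\iota_j$ converges by Lemma \ref{cal}.

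Since $|W|\le C|t|^{-1/4}$ on $\{x=0\}$, we can center the second cylinder so that $f$ maps $\{x=0\}$ into $\{|x|\le C|t|^{3/4}\}$. Parabolic blow-ups of $f$ at the origin then subconverge to an isometry $F$ that commutes with dilations. If $u$ is homogeneous of degree $d$, it follows that $u'\circ F-u$ has no terms of degree $d$ or less. But it lies in $\PP_d$, because $\iota$ preserves $\PP_1$. Hence $u'\circ F=u$ and $\E(q_j)\to0$, which is a contradiction.

\medskip\emph{Case 4: $\dd^2R(q_j)$ and $\dd(q_j)$ are bounded.} Both framed flows converge to $\C$, and $\iota_j$ converges to the identity. So $e_j\to0$, and $\Lambda_j$ is comparable to $e_j$. By the definition of $\iota$, we have $u(o_j)=u'(o_j')$ for all $u$. The derivatives along the first two frame vectors also agree, and so do all first derivatives of the basis elements dual to $\nabla_3u$ and $\nabla_4u$. Together with Lemmas \ref{local}(b) and \ref{glue}, this proves (a).

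Normalize the limit triple by $\Lambda_j$. It obeys (\ref{wt}) for $t\le-1$. Solving (\ref{gauge}) as in Case 3 and using (S), we get $h=P\Rc+\nabla\nabla u_0$. The last term is removed by $X=-\frac12\nabla u_0$, which satisfies $\tilde\Box X=0$.

It remains to exclude $P=0$. In that case the modified maps satisfy $f_j^*g'-g=o(\Lambda_j)$, and (S) shows that $\dot u\in\PP_d(\C)$ whenever $u\in\PP_d(\C)$. The frame pulled back from $o_j'$ is now adapted up to $o(\Lambda_j)$. So its displacement divided by $\Lambda_j$ converges to a vector tangent to the adapted frames of $\C$. The isometry group is transitive on these frames, so this vector comes from a Killing field $K$.

Let $u$ be a basis element. Linearizing the conditions that define $u$ and $u'$ shows that the functionals (\ref{jets}) annihilate $\dot u+Ku$. For $u\in\PP_1$ this applies to the first three, which suffices. Hence $\dot u=-Ku$, and the triple is trivial. This contradiction proves (b).
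\end{proof}

\chapter{Bubble-sheet ovals\label{Ov}}

We shall use the following first variations on $\C$, for a function $P(x)$:
\begin{equation}
DR[P\Rc]=-R\,\Delta P-\tfrac12R^2P,\qquad D\Rc[P\Rc]\big|_{\R^2}=-\tfrac12R\,\nabla\nabla P.\label{var}
\end{equation}
If $P$ is affine, then $D\Rc[P\Rc]=0$ and $D\log|\Rc|^2[P\Rc]=-RP$.

\section{The tips of an oval\label{asym}}

In this section we verify that every oval gives rise to tame sequences. Fix an oval $M$ extinct at $t=0$ and a point $p$ at time $-1$. Let $Z=\{z\in\PP_1:z(p)=0\}$, and base $\ell$, $\nu$, and $\|\cdot\|_r$ at $p$.

\begin{lemma}\label{linear}
Let $h_j=\nabla\nabla z_j+c_j\Rc\ne0$ with $z_j\in Z$, and let $r_j\to\infty$. In the blow-downs at $(p,r_j)$, suitable multiples of $h_j$ subconverge to $P\Rc$ with $P\ne0$ affine. These multiples are bounded by $C(1+\tau+\tau\ell)^{7/8}G_1$.
\end{lemma}

\begin{proof}
Lemma \ref{cal}(a) and interior estimates give $\|h_j\|_r=O(r^{3/2})$ as $r\to\infty$. Choose $r_j'\ge r_j$ that maximizes $r^{-7/4}\|h_j\|_r$ to within a factor of $2$. Blow down at $r_j'$ and normalize so that $\|h_j\|_1=1$. Theorem \ref{LYH} at the scale $r^2=1+\tau+\tau\ell$ gives the stated bound.

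So there is a nonzero limit $h$ on $\C$, with $\|h\|_r\le2r^{7/4}$ for $r>\lim r_j/r_j'$. By (S), $h=P\Rc$ with $P$ affine. Such an $h$ violates the last bound for small $r$, so $r_j'/r_j$ is bounded.
\end{proof}

\begin{proposition}\label{hess}
There is a basis $z_1,z_2$ of $Z$ with $|\nabla z_i|\le1$ such that, in the blow-downs at $(p,r)$ as $r\to\infty$,
\[
z_i/r\to x_i,\qquad n_r^{-1}\nabla\nabla z_i\to-x_i\Rc,\qquad\text{where }n_r\doteqdot\frac{r}{4\log r}.
\]
\end{proposition}

\begin{proof}
Let $s=\log\tau$ and $w_z=\langle\nabla\nabla z,\Rc\rangle/|\Rc|^2$. For large $s$, define an inner product $A$, an endomorphism $\alpha$, and a functional $c$ on $Z$ by
\begin{gather*}
A(z,z')=\int\langle\nabla z,\nabla z'\rangle\,d\nu,\qquad c(z)=\int w_z\,d\nu,\\
A(\alpha z,z')=-\int\langle\nabla w_z,\nabla z'\rangle\,d\nu .
\end{gather*}
Norms on $Z$ are taken with respect to $A$. By Lemma \ref{cal}(b), $A$-orthonormal bases converge in the blow-downs to Euclidean coordinates. Hence $|\alpha|\to0$. All error terms below are uniform in $z$, because Lemma \ref{linear} applies to arbitrary sequences.

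\emph{Step 1: the Hessians.} Since $M$ is compact and $R>0$, taking the trace and integrating shows that $\nabla\nabla z$ is not a multiple of $\Rc$ for $z\ne0$. Apply Lemma \ref{linear} to $\nabla\nabla z-c(z)\Rc$. The limit $P$ has mean zero, so it is linear and nonzero. Thus $\alpha$ is invertible. Also, $n_s\doteqdot e^{s/2}|\alpha z|$ satisfies
\[
n_{s+1}=(e^{1/2}+o(1))n_s,\qquad c_{s+1}(z)=c_s(z)+o(n_s).
\]
It follows that $c_s(z)=o(n_s)$. So after rescaling to $\tau=1$,
\begin{equation}
\nabla\nabla z=-(\alpha z)\Rc+o(|\alpha z|),\qquad w_z=-\alpha z+o(|\alpha z|).\label{lead}
\end{equation}
This holds smoothly on compact sets. Globally, $\nabla\nabla z$, $w_z$, and their derivatives are bounded by $|\alpha z|$ times polynomials in $\ell$. The identity $\Rc(\nabla z)=\operatorname{div}\nabla\nabla z-\nabla\Delta z$ gives
\[
\Rc(\nabla z,\nabla z')=A(\alpha z,z')+o(|\alpha z||z'|).
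\]
So $\alpha$ is symmetric and non-negative up to $o(|\alpha|)$.

\emph{Step 2: the deviation from $\C$.} The tensors $\nabla\Rc$ and $Y\doteqdot\Rm*\Rc-\frac12R\Rc$ vanish on $\C$. We claim that at $\tau=1$ they and their derivatives are bounded by $|\alpha|$ times polynomials in $\ell$.

Apply Proposition \ref{compare} with $M_j=\C$. Take $M_j'$ to be $M$, rescaled and translated in time so that $R(o_j')=1$ at a point $o_j'$ of the core. The image of $f_j$ contains a ball whose radius is a negative power of $\Lambda_j$. Using Lemma \ref{glue} on this ball, and (K1) and (K2) outside it, we get the claim with $\Lambda_j$ in place of $|\alpha|$.

Since $R(o_j)=R(o_j')$, formula (\ref{var}) shows that $P$ is not constant. Hence $\Lambda_j^{-1}\nabla R\to-\frac12\nabla P\not\equiv0$. But $\langle\nabla z,\nabla R\rangle=DR[2\nabla\nabla z]=O(|\alpha z|)$. So $\Lambda_j\le C|\alpha|$, which proves the claim.

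\emph{Step 3: the equation for $\alpha$.} The tensor $k=\nabla\nabla z-w_z\Rc$ is orthogonal to $\Rc$. Expanding $\Box\langle k,\Rc\rangle=0$ with (\ref{L}) gives
\[
\Box w_z=\langle\nabla\log|\Rc|^2,\nabla w_z\rangle+|\Rc|^{-2}\big(4\langle k,Y\rangle-2\langle\nabla k,\nabla\Rc\rangle\big).
\]
By Steps 1 and 2, the last term is $o(|\alpha||\alpha z|)$. For any $z'\in Z$,
\[
\langle\nabla\log|\Rc|^2,\nabla z'\rangle=D\log|\Rc|^2[2\nabla\nabla z']=2\alpha z'+o(|\alpha z'|).
\]
Hence $\Box w_z=-2\alpha^2z+o(|\alpha||\alpha z|)$, smoothly and with polynomial bounds. Integrating (\ref{Boch}) against $\nu$, we obtain
\[
\frac{dA}{ds}=O(|\alpha|^2)A,\qquad\frac{d\alpha}{ds}=\big(-2\alpha+o(|\alpha|)\big)\,\alpha .
\]

Put $a=\tr\alpha$, which is comparable to $|\alpha|$, and $\mu=a^{-2}\det\alpha\ne0$. Then $-o(1)\le\mu\le\frac14+o(1)$, and
\[
a'=-2a^2(1-2\mu+o(1)),\qquad(\log|\mu|)'=a\,(2-8\mu+o(1)).
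\]
The first equation shows that $a$ is comparable to $1/s$, so $\int a\,ds=\infty$. The second then forces $\mu\to1/4$. Hence $2s\alpha\to\mathrm{id}$.

Since $\int|\alpha|^2ds<\infty$, the inner products $A$ converge to an inner product. Let $z_1,z_2$ be orthonormal for it. As $|\nabla z_i|^2$ is a subsolution, $|\nabla z_i|\le1$. The remaining assertion is (\ref{lead}).
\end{proof}

\begin{proposition}\label{tame}
For any $T_j\to\infty$, the flows $T_j^{-1}g(T_jt)$, with the functions $z_i/\sqrt{T_j}$, form a tame sequence.
\end{proposition}

\begin{proof}
Let $q_j\in M$ have times $t_j\to-\infty$. Apply Lemma \ref{locate} to $p$ and $q_j$ at the scale $\sqrt{|t_j|}$. In its case (a), $\ell_p(q_j)$ is bounded by (K2), and both (T1) and (T2) follow from (K3).

In its case (b), $z(q_j)/r_j\to x_0\ne0$ with $r_j^2/|t_j|\to\infty$. Since $R\ge c/|t|$, we get $\dd^2R(q_j)\to\infty$. So only (T1) needs proof. Put $n_j=n_{r_j}$ and $\rho_j=R(q_j)^{-1/2}=o(r_j)$, and consider
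\[
h_j^i=n_j^{-1}\nabla\nabla z_i+x_{0,i}\Rc .
\]
In the blow-downs this converges to $(x_{0,i}-x_i)\Rc$, with the bound of Lemma \ref{linear}. Hence $\limsup\|h_j^i\|_{q_j,\theta r_j}\le C\theta$ for each $\theta\in(0,1]$. By Theorem \ref{LYH}, $h_j^i\to0$ in the blow-ups at $q_j$, for $t<0$.

Because $|\nabla\nabla z_i|\le C\sqrt R$ and $x_0\ne0$, it follows that $n_j\le C\rho_j$. So the functions $(z_i-z_i(q_j))/\rho_j$ converge in the blow-ups to caloric functions $\zeta_i$ with $\nabla\nabla\zeta_i=c_i\Rc$. That is, the vector fields $c_i\partial_t+\nabla\zeta_i$ are parallel.

We check that $\zeta_1,\zeta_2$ are independent modulo constants. Let $z$ be a unit combination of $z_1,z_2$, and base $\tau$, $\ell$, and $\nu$ at $q_j$. Theorem \ref{LYH} gives $|\nabla\nabla z|\le Cn_j\tau^{-1}(1+\ell)^5$ for $\tau\le r_j^2$. Also $\int|\nabla z|^2d\nu\to1$ at $\tau=r_j^2$. By (\ref{Boch}), at $\tau=K\rho_j^2$ this integral is at least
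\[
1-o(1)-\frac{Cn_j^2}{K\rho_j^2},
\]
which exceeds $1/2$ for large fixed $K$.

Some nonconstant combination of $\zeta_1,\zeta_2$ has zero Hessian, so the limit splits off a line. Its other factor carries a nonconstant function whose Hessian is a multiple of $\Rc$, and is therefore noncompact. By (K4), the limit is a model.
\end{proof}

\section{Rigidity}

Let $\lambda_1\le\lambda_2$ denote the two smallest eigenvalues of $\Rc/R$.

\begin{theorem}\label{rigid}
Let $M$ be an oval. Each sufficiently early time-slice contains a point $o$ with $\nabla R(o)=0$ that has the following property. If $o'$ is a space-time point of an oval $M'$ with
\[
\nabla R(o')=0,\qquad\lambda_1(o')=\lambda_1(o),\qquad\lambda_2(o')=\lambda_2(o),
\]
then $M'$ is isometric to $M$ up to parabolic scaling and time translation. Moreover, $\lambda_i(o)\to0$ as $t\to-\infty$.
\end{theorem}

\begin{proof}
By (\ref{var}) and Proposition \ref{hess}, $4\log r\,\langle\nabla z_i,\nabla R\rangle\to x_i$ in the blow-downs at time $-1$. So the minimum of $R$ on the region corresponding to $\{|x|\le1\}$ is attained at an interior point $o$. Clearly $\lambda_i(o)\to0$.

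Suppose the conclusion fails at points $o_j$ whose times tend to $-\infty$, with ovals $M_j'$ and points $o_j'$. Rescale $M$ so that $o_j$ lies at time $-1$. This sequence is tame by Proposition \ref{tame}. Rescale and translate $M_j'$ so that $o_j'$ lies at time $-1$ and $R(o_j')=R(o_j)$. The limit of $(M_j',o_j')$ has two null Ricci directions, so it is $\C$ by (K4). Choose Ricci eigenframes at $o_j$ and $o_j'$, and apply Proposition \ref{compare}.

If $\Lambda_j=0$, then $f_j$ is an isometry of flows for $t\le-1$, and hence for all time. This is excluded, so $\Lambda_j>0$.

The quantities $R$, $\nabla R$, and $\Rc(e_k,e_l)$ for $k,l\le2$ agree in the two frames. On $\C$ they are unchanged to first order by any displacement of the frame, and hence by adding $\mathcal L_Xg$. So their variations in the direction $P\Rc$ vanish at the limit point. By (\ref{var}), $\nabla\nabla P$, $\nabla P$, and $P$ all vanish there. This contradicts $P\ne0$.
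\end{proof}

\section{Ellipsoids}

It remains to show that ellipsoidal solutions attain all small values of $(\lambda_1,\lambda_2)$. We first exclude quotients.

\begin{lemma}\label{top}
A nonflat shrinker that is a pointed limit of metrics on $S^4$ with $\Rm>0$ is $S^4$, $\R\times S^3$, or $\C$.
\end{lemma}

\begin{proof}
We go through the list in (K3). A compact limit is $S^4$. A nontrivial quotient of $\C$ contains an $\mathbb{RP}^2$ with flat normal bundle, whereas every $\mathbb{RP}^2\subset S^4$ has normal Euler number $\pm2$ \cite{Ma}. A quotient of $\R\times S^3$ that reflects $\R$ contains a closed one-sided hypersurface, which $S^4$ does not.

This leaves $\R\times S^3/\Gamma$ with $\Gamma\ne1$. Hamilton's surgery \cite[\S D]{H97} preserves $\Rm>0$. Applied to one side of the neck, it gives a closed oriented orbifold with $\Rm>0$ and exactly one singular point. By \cite[Proposition 5.2]{BW}, this orbifold is $S^4/G$ with $G\subset SO(5)$. Every nontrivial element of $G$ fixes exactly two points, and all these points form one orbit. Counting them gives $2(|G|-1)=|G|(1-1/|\Gamma|)<|G|$, which is impossible.
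\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $g^{L,a}(t)$ be the Ricci flow from $E^{L,a}$. It has $\Rm>0$ and shrinks to a round point. The two largest principal curvatures of $E^{L,a}$ are equal, so its mean curvature satisfies $H^2\le8R$. The Michael--Simon inequality then bounds Perelman's entropy below at all scales, uniformly in $L$ and $a$. So these flows are uniformly noncollapsed.

As in \cite[\S2]{Has}, (K1)--(K3) therefore apply to them at points where $tR\to\infty$ and at scales $\tau=o(t)$. At such scales $V\ge2/e-o(1)$. Otherwise, monotonicity would give slightly larger scales on which $V$ is nearly constant, and hence a shrinker excluded by Lemma \ref{top}. In particular, blow-up limits are admissible.

Fix a point $o$ on the totally geodesic sphere $\{x_1=x_2=0\}$. By symmetry, $\nabla R(o)=0$, and the unit vectors $e_1,e_2$ in the directions $x_1,x_2$ are Ricci eigenvectors. Put
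\[
\psi_i(a,t)=\Rc(e_i,e_i)/R\ \text{ at }(o,t),\qquad\sigma=\psi_1+\psi_2 .
\]
The area of the sphere is initially $4\pi$ and has derivative at most $-8\pi$. So the flow is extinct by time $1/2$. As $L\to\infty$, the flows based at $o$ converge for $t<1/2$ to a shrinking cylinder, by pseudolocality and uniqueness.

\emph{Claim. There is $\sigma_0>0$ such that, for large $L$, if $\sigma(a,t)\le\sigma_0$, then $\sigma(a,t')<1/4$ for all $t'\le t$.}

If not, there are $L_j\to\infty$ and $t_j'<t_j$ with $\sigma(a_j,t_j')=1/4$ and $\sigma(a_j,t_j)\to0$. Both times tend to $1/2$. The blow-ups at $q_j=(o,t_j)$ converge to $\C$ by (K4). By monotonicity of $V_{q_j}$ and (K3), so do all blow-downs at scales $R(q_j)^{-1}\ll\tau\ll1$. Hence, as long as $\ell_{q_j}\le3$ along the worldline of $o$, we have $\tau R\le2$ there. The $\mathcal L$-length of the worldline then gives $\ell_{q_j}\le2$. By continuity, $o$ stays in the core back to time $t_j'$. So $\sigma(a_j,t_j')\to0$, which is a contradiction. This proves the claim.

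Now fix $\lambda_1,\lambda_2>0$ with $\lambda_1+\lambda_2\le\sigma_0$, and let $L$ be large. Consider the disk of parameters $(a,t)$ with $\delta\le a\le1-\delta$ and with $t$ running from $0$ to just before extinction. On the edge $t=0$ we have $\psi_i<\lambda_i$. On the opposite edge, $\sigma$ is close to $1/2$.

As $a\to0$, the flow converges to the product of a line and a three-dimensional flow that becomes round. On this product, $\psi_1=0$ and $\psi_2\to1/3$. So for small $\delta$, on the edge $a=\delta$ we have $\psi_1<\lambda_1$ until $\sigma$ reaches $1/4$. After that $\sigma>\sigma_0$, by the claim. The edge $a=1-\delta$ is symmetric.

The image of the boundary under $(\psi_1,\psi_2)$ thus consists of three arcs, lying in turn in the half-planes
\[
\{\psi_1<\lambda_1\},\qquad\{\sigma>\lambda_1+\lambda_2\},\qquad\{\psi_2<\lambda_2\}.
\]
It therefore winds once around $(\lambda_1,\lambda_2)$. Hence $(\psi_1,\psi_2)=(\lambda_1,\lambda_2)$ at some $(a_L,t_L)$.

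As $L\to\infty$, we have $t_L\to1/2$ and $R(o,t_L)\to\infty$. So the blow-ups converge to an admissible flow $(M',o')$. It has $\Rc(o')>0$, so it is irreducible by (K4). It has orientation-reversing isometries, so it is not K\"ahler. Thus $\Rm>0$ by \cite{H86}. Since $M'$ contains a totally geodesic $2$-sphere, it is compact by the Gromoll--Meyer theorem. So it is an ellipsoidal solution on $S^4$.

As $\lambda_1+\lambda_2\to0$, the flows $(M',o')$ converge to $\C$ by (K4). For small $\lambda_1+\lambda_2$, the density of the asymptotic shrinker of $M'$ is therefore close to $2/e$. By (K3), $M'$ is an oval.

Given any oval $M$, take $(\lambda_1,\lambda_2)$ to be the values at a sufficiently early point $o$ provided by Theorem \ref{rigid}. They are positive because $\Rm>0$. That theorem shows that $M$ is isometric to $M'$, up to scaling and time translation.
\end{proof}

\begin{proof}[Proof of Corollary A]
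By \cite{H86}, the solution is a product of two surfaces, is K\"ahler, or has $\Rm>0$ on $S^4$. Two-dimensional $\kappa$-solutions are round \cite[\S11.3]{P}, and K\"ahler $\kappa$-solutions are Hermitian symmetric \cite{Li}. In the remaining case, Lemma \ref{top} leaves three asymptotic shrinkers. If the shrinker is $S^4$, the solution is round by the pinching estimate of \cite{H86}. If it is $\R\times S^3$, the solution is Perelman's oval \cite{Heb,BDNS}. If it is $\C$, the Main Theorem applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022).
\bibitem{BL1} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.
\bibitem{BL2} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.
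\bibitem{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).
\bibitem{Br} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).
\bibitem{BDNS} S. Brendle, P. Daskalopoulos, K. Naff, and N. \v{S}e\v{s}um, \emph{Uniqueness of compact ancient solutions to the higher-dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).
\bibitem{BDS} S. Brendle, P. Daskalopoulos, and N. \v{S}e\v{s}um, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).
\bibitem{ChZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).
\bibitem{CZ} L. Cheng and Y. Zhang, \emph{Perelman-type no breather theorem for noncompact Ricci flows}, arXiv:2011.14973.
\bibitem{CDDHS} B. Choi, P. Daskalopoulos, W. Du, R. Haslhofer, and N. \v{S}e\v{s}um, \emph{Classification of bubble-sheet ovals in $\R^4$}, Geom. Topol. 29 (2025).
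\bibitem{CH} K. Choi and R. Haslhofer, \emph{Classification of ancient noncollapsed flows in $\R^4$}, preprint (2024).
\bibitem{CC} B. Chow and S.-C. Chu, \emph{A geometric interpretation of Hamilton's Harnack inequality for the Ricci flow}, Math. Res. Lett. 2 (1995).
\bibitem{CK} B. Chow and D. Knopf, \emph{New Li--Yau--Hamilton inequalities for the Ricci flow via the space-time approach}, J. Differential Geom. 60 (2002).
\bibitem{RF3} B. Chow et al., \emph{The Ricci Flow: Techniques and Applications, Part III}, Amer. Math. Soc., 2010.
\bibitem{DDSZ} P. Daskalopoulos, W. Du, N. \v{S}e\v{s}um, and Z. Zhao, \emph{Unique asymptotics of $SO(k)\times SO(n-k+1)$ symmetric ancient ovals of Ricci flow}, arXiv:2607.03383.
\bibitem{De} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.
\bibitem{Di} Y. Ding, \emph{An existence theorem of harmonic functions with polynomial growth}, Proc. Amer. Math. Soc. 132 (2004).
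\bibitem{DH} W. Du and R. Haslhofer, \emph{Hearing the shape of ancient noncollapsed flows in $\R^4$}, Comm. Pure Appl. Math. 77 (2024).
\bibitem{Fa} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.
\bibitem{H86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
\bibitem{H97} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).
\bibitem{Has} R. Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, arXiv:2308.01448.
\bibitem{Heb} A. G. Hebbar, \emph{$\kappa$-solutions with the round cylinder as an asymptotic shrinker}, arXiv:2605.14905.
\bibitem{Li} Y. Li, \emph{Ancient solutions to the K\"ahler Ricci flow}, Geom. Topol. 28 (2024).
\bibitem{Ma} W. Massey, \emph{Proof of a conjecture of Whitney}, Pacific J. Math. 31 (1969).
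\bibitem{MW} O. Munteanu and J. Wang, \emph{Positively curved shrinking Ricci solitons are compact}, J. Differential Geom. 106 (2017).
\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{Ye} R. Ye, \emph{On the $l$-function and the reduced volume of Perelman I, II}, Trans. Amer. Math. Soc. 360 (2008).
\end{thebibliography}

\end{document}
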